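\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\sfM}{\mathsf M}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\begin{document}

\title[Travel times of one reflection]{Determination of a medium and a reflector from the travel times of one reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Waves are sent from a small piece $\Gamma$ of a hypersurface, reflected from an unknown hypersurface $\Sigma$, and recorded on $\Gamma$. Their travel time is the lower envelope of the distance sum functions, $T(s,r)=\min_{y\in\Sigma}(d(s,y)+d(y,r))$. The medium is unknown and contains no sources. We prove that for a generic medium of dimension $n\ge3$, the germ of $T$ at one point of the diagonal determines, up to an isometry, the reflector and the medium near the whole ray from that point to the reflector. The emission times and the clocks of the receivers may be unknown. The medium may be Riemannian or Finslerian, as in anisotropic elasticity, and it may jump across unknown interfaces. The competing medium is not assumed to be generic or close to the true one. For isotropic media the wave speed and the position of the reflector are determined absolutely, so there is generically no velocity--depth ambiguity. We also show that in every medium the reflection from a generic reflector determines the distance functions of the points of the reflector.
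\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation of the problem}
Lassas and Saksala \cite{LS} proved that a Riemannian manifold is determined by the differences of the arrival times of waves from unknown point sources, provided that the sources fill the unknown region. Their aim was the imaging of the Earth's subsurface. They point out that their assumptions are idealized, and that elastic waves call for Finsler metrics.

Most of the subsurface contains neither sources nor point scatterers. What it does contain are reflecting surfaces. A scatterer at $y$ would give us the distance sum function $D^+_y(s,r)=d(s,y)+d(y,r)$ mentioned in \cite{LS}, where $s$ is the source and $r$ is the receiver. A reflector $\Sigma$ gives only the envelope of these functions,
\begin{equation}\label{eq:T}
T(s,r)=\min_{y\in\Sigma}\big(d(s,y)+d(y,r)\big).
\end{equation}
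Reflection tomography asks for both the medium and $\Sigma$ when $T$ is given.

There are two classical obstacles. A late echo may come from a slow medium or from a deep reflector, which is known as the velocity--depth ambiguity \cite{Bi}. Moreover, the rays cross each point in a narrow cone of directions, so the linearized problem is not elliptic. Uniqueness does fail for horizontally layered media, see Appendix A. We show that in dimensions three and higher such failures are exceptional, even when the sources and the receivers are confined to an arbitrarily small patch.

\subsection{Definitions and the main result}
All manifolds and hypersurfaces are smooth and without boundary.

\begin{definition}
A smooth and strongly convex Finsler metric $F$ is admissible if it is reversible and its dual norm $F^*(x,\xi)$ extends, near every point with $\xi\ne0$, to a smooth function of real $x$ and complex $\xi$ that is holomorphic in $\xi$.

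A medium on a manifold $M$ consists of a locally finite family of disjoint hypersurfaces, called interfaces, and an admissible metric $F$ on their complement. We require that, locally and from either side, $F$ extends across each interface as an admissible metric.

A model is a quadruple $(M,F,\Gamma,\Sigma)$, where $F$ is a medium on $M$ and $\Gamma,\Sigma\subset M$ are disjoint hypersurfaces that do not meet the interfaces.
\end{definition}

Every smooth Riemannian metric is admissible. So are the metrics of elastic pressure waves, see Section \ref{sec:appl}. No analyticity in $x$ is assumed.

\begin{definition}
A normal ray of a model is an embedded piecewise smooth path $\gamma$ from a point $z\in\Gamma$ to a point $y\in\Sigma$ with the following properties. It meets $\Gamma\cup\Sigma$ only at its ends, it is transversal to $\Gamma$, and it crosses transversally the interfaces that it meets. It is a critical point of the length among the paths from $z$ to $\Sigma$, and its second variation is positive definite.
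\end{definition}

For example, in a complete Riemannian manifold a shortest path to a closed hypersurface $\Sigma$, from a point outside the cut locus of $\Sigma$, has a positive definite second variation.

Given a normal ray $\gamma$, we denote by $d(s,x)$ the length of the geodesic from $s$ to $x$ that runs close to $\gamma$ and is refracted at the interfaces by Snell's law. We take the minimum in \eqref{eq:T} over the points of $\Sigma$ near $y$. This defines the germ of a smooth function $T$ at $(z,z)\in\Gamma\times\Gamma$. The points of $\Gamma$ near $z$ are the initial points of normal rays close to $\gamma$. We call the union of these rays a \emph{tube around $\gamma$}. It is a neighborhood of $\gamma$ in the region between $\Gamma$ and $\Sigma$, see Lemma \ref{lem:basic}.

Let $(\wt M,\wt F,\wt\Gamma,\wt\Sigma)$ be a second model, with a normal ray $\wt\gamma$ from $\wt z$ to $\wt y$. We say that the \emph{reflection data at $\gamma$ and $\wt\gamma$ are equivalent} if there are a germ of a diffeomorphism $\phi:(\Gamma,z)\to(\wt\Gamma,\wt z)$ and functions $a,b$ such that
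\begin{equation}\label{eq:data}
\wt T(\phi(s),\phi(r))=T(s,r)+a(s)+b(r)\qquad\text{for $s,r$ near $z$.}
\end{equation}
The function $a$ accounts for unknown emission times, as in \cite{LS}. The function $b$ accounts for unknown delays at the receivers.

We give $C^\infty(M)$ its usual Fr\'echet topology. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(M,F_0,\Gamma,\Sigma)$ be any model of dimension $n\ge3$. There is a dense $G_\delta$ set $\mathcal G\subset C^\infty(M)$ such that the following holds for $F=e^cF_0$, $c\in\mathcal G$.

Let $\gamma$ be any normal ray of $(M,F,\Gamma,\Sigma)$ and let $\wt\gamma$ be a normal ray of an arbitrary model $(\wt M,\wt F,\wt\Gamma,\wt\Sigma)$. Assume \eqref{eq:data}. Then there are tubes $\Omega$ and $\wt\Omega$ around $\gamma$ and $\wt\gamma$, and a bi-Lipschitz homeomorphism $\Psi:\Omega\to\wt\Omega$, such that
\begin{enumerate}
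\item[(i)] $\Psi=\phi$ on $\Omega\cap\Gamma$ and $\Psi(\Omega\cap\Sigma)=\wt\Omega\cap\wt\Sigma$;
\item[(ii)] $\Psi$ is smooth and $\Psi^*\wt F=F$ near every point $x$ such that neither $x$ nor $\Psi(x)$ lies on an interface.
\end{enumerate}
Moreover, $a(s)+b(r)=0$ near $(z,z)$.
\end{theorem}

If there are no interfaces, $\Psi$ is a smooth isometry. Only one scalar function in one of the two media is required to be generic. In the Earth this function can be the density. The second medium may have any anisotropy and any number of interfaces.

The map $\Psi$ takes normal rays to normal rays and preserves the length along them. Therefore, if the regions between the two hypersurfaces are foliated by normal rays in both models, and \eqref{eq:data} holds near the whole diagonal for a diffeomorphism $\phi:\Gamma\to\wt\Gamma$, then the local maps fit together to an isometry of the whole regions.

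The genericity assumption cannot be removed, see Appendix A. We prove no stability estimate, and the method says nothing about $n=2$.

Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, which has six subsections. In the first we unfold the reflected rays into the orbits of a time-dependent Hamiltonian. In the second we estimate the momentum derivatives, of any order, of functions that are constant on the rays. The constants depend on a \emph{fixed} number of derivatives of the medium, and this is what allows an arbitrary competitor. In the third we deduce that a weak and rapid oscillation of $T$ must be conormal to the family of rays through some point. In the fourth we use such oscillations and Baire's theorem. In the fifth we show that the rays through a point correspond to the rays through a point, and in the sixth we recover the metric. Section \ref{sec:appl} contains the applications.

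\subsection{A reflector as a family of point sources}
One can also leave the medium arbitrary and take the reflector to be generic. Then the envelope \eqref{eq:T} determines the functions of which it is the envelope.

\begin{theorem}\label{thm:refl}
Let $F$ be any medium on a manifold $M$ of dimension $n\ge3$, and let $\Gamma$ be a hypersurface that does not meet the interfaces. Let $\Sigma_0\times(-1,1)\subset M$ be a tubular neighborhood of a compact hypersurface, disjoint from $\Gamma$ and from the interfaces. For $u$ in a dense $G_\delta$ subset of $C^\infty(\Sigma_0;(-1,1))$, the graph $\Sigma$ of $u$ has the following property.

If \eqref{eq:data} holds for a normal ray of $(M,F,\Gamma,\Sigma)$ and a normal ray of an arbitrary model, then there is a germ of a diffeomorphism $\Psi:(\Sigma,y)\to(\wt\Sigma,\wt y)$ such that
\[
\wt d(\phi(s),\Psi(x))=d(s,x)+\tfrac12\big(a(s)+b(s)\big)
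\]
for $(s,x)\in\Gamma\times\Sigma$ near $(z,y)$.
\end{theorem}

In particular, $T$ determines the unindexed collection of the distance difference functions $D_x(s_1,s_2)=d(s_1,x)-d(s_2,x)$, for $x\in\Sigma$ near $y$. These are the data of \cite{LS} for sources placed on the reflector.

\subsection{Earlier results and the related inverse problems}

\subsubsection{Interior sources and scatterers}
Ivanov localized the theorem of \cite{LS}, proved its stability under bounded geometry \cite{Iv1}, and extended it to manifolds with an arbitrary boundary \cite{Iv2}. De Hoop, Ilmavirta, Lassas and Saksala \cite{dHILS} recovered fiberwise analytic Finsler metrics, including the elastic ones, from the boundary distance functions of all interior points. We follow them in using analyticity in the fibers. Distance sums occur in the broken scattering relation of Kurylev, Lassas and Uhlmann \cite{KLU}. De Hoop, Holman, Iversen, Lassas and Ursin \cite{dH} generalized the method of Dix \cite{Di} by using the travel times of waves diffracted from interior points. These uniqueness theorems need sources or scatterers that are dense in the region to be determined. In Theorem \ref{thm:main} there are none.

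\subsubsection{Boundary and lens rigidity}
Boundary distances determine simple surfaces \cite{PU}, and lens data determine manifolds of dimension $n\ge3$ that have a convex foliation \cite{SUV}. The recent preprints \cite{Su,Te} treat lens rigidity of surfaces and the linear problem on all simple manifolds. These results use rays in all directions, or short rays near a convex boundary. The generic theorem closest to ours is due to Stefanov and Uhlmann \cite{SU}. It allows incomplete lens data, but the conormal bundles of the rays must cover the cotangent bundle, and the two metrics must be close to each other. Neither assumption is made here.

\subsubsection{Reflection tomography}
Dix \cite{Di} treated horizontally layered media with a reflector below each layer. The trade-off between speed and depth is analyzed, for special or linearized models, in \cite{Bi,BLR}. For the additional ambiguity in anisotropic media, see \cite{AT}. Non-uniqueness caused by rearranging layers goes back to Gerver and Markushevich \cite{GM}. We do not know of an earlier uniqueness theorem for the nonlinear problem with a single unknown reflector, a general laterally varying medium and a limited aperture.

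\subsubsection{Origin of the tools}
The quadratic form in Lemma \ref{lem:energy} is a modification of the one behind the Pestov identity \cite{PS}. We insert a Fourier multiplier in it, so that it works for high derivatives and across jumps of the medium. Proposition \ref{prop:range} can be seen as a nonlinear, high frequency counterpart of John's range condition \cite{Jo}. The use of monotone Hessians and the rank one argument in Lemma \ref{lem:points} follow Yi \cite[Section 3]{Yi}.

\section{Proof of the main result}\label{sec:proof}

\subsection{Notations and basic facts on reflected rays}\label{sec:unfold}
Put $m=n-1$ and let $\gamma$ be a normal ray. Choose coordinates $(t,q)\in[-1,0]\times\R^m$ near $\gamma$, continuous and smooth on each closed layer between the interfaces, in which $\gamma=\{q=0\}$, $\Gamma=\{t=-1\}$, $\Sigma=\{t=0\}$, and the interfaces are level sets of $t$. The coordinates on $\Gamma$ can be prescribed.

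Near the momenta of $\gamma$, the unit covectors have the form
\[
p\cdot dq-H(t,q,p)\,dt .
\]
By the implicit function theorem, $H$ is smooth on each closed layer and extends holomorphically in $p$. Strong convexity gives $H_{pp}>0$. The geodesics near $\gamma$ are the solutions of
\begin{equation}\label{eq:ham}
\dot q=H_p,\qquad \dot p=-H_q .
\end{equation}
Snell's law and the law of reflection say that $p$ is continuous.

We parametrize the returning part of a reflected ray by $t\in[0,1]$, so that its position is $(-t,q(t))$. Since $F$ is reversible, this part solves \eqref{eq:ham} with
\[
H(t,q,p):=H(-t,q,-p),\qquad t>0 .
\]
Thus a reflected ray is a continuous solution of \eqref{eq:ham} on $[-1,1]$. The values $t=0,\pm1$ and the finitely many other values at which $H$ is not smooth are called the \emph{jump times}.

The second variation of the reflected ray along $\gamma$, with both ends fixed, is the sum of two second variations of $\gamma$ with the end on $\Sigma$ free. Hence it is positive definite. As $H_{pp}>0$, it is coercive, so the same holds for the nearby reflected rays. These rays therefore have no conjugate points, and they are parametrized by
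\[
w=(s,r)=(q(-1),q(1))
\]
in a neighborhood $\W$ of $(z,z)$. We write them as $(q(t,w),p(t,w))$. Their length is $T(w)=\int(p\cdot\dot q-H)\,dt$, and
\begin{equation}\label{eq:mom}
p(-1,w)=-\p_sT(w),\qquad p(1,w)=\p_rT(w).
\end{equation}
We choose $\W$ to be a product of two balls centered at zero in the coordinates $(q(0,w),p(0,w))$. With $\iota(s,r)=(r,s)$ we have
\begin{equation}\label{eq:sym}
q(-t,\iota w)=q(t,w).
\end{equation}
The normal rays are those with $s=r$, or equivalently $p(0,w)=0$.

For fixed $t$, the level sets of $q(t,\cdot)$ in $\W$ are called the \emph{pencils} at time $t$. A pencil consists of the rays through one point. Its tangent and conormal spaces are
\[
V(t,w)=\ker d_wq(t,w),\qquad \Lambda(t,w)=\{\eta\cdot d_wq(t,w);\ \eta\in\R^m\}.
\]

\begin{lemma}\label{lem:basic}
If $\W$ is small enough, the following hold.
\begin{enumerate}
\item[(i)] $V(t,w)\cap V(t',w)=\{0\}$ for $t\ne t'$.
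\item[(ii)] The map $(t,s)\mapsto(t,q(t,(s,s)))$, where $t\in[-1,0]$ and $s$ is near $z$, is a bi-Lipschitz parametrization of a neighborhood of $\gamma$ in $\{-1\le t\le0\}$. It is a diffeomorphism on each closed layer.
\item[(iii)] In the coordinates $(r,\pi)$ on $\W$, where $\pi=\p_rT$, the space $V(t,w)$ for $t<1$ is the graph $\{\delta\pi=Q(t,w)\delta r\}$ of a symmetric matrix. This matrix is continuous, smooth in $w$ and piecewise smooth in $t$, and $\p_tQ>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim (i) is the absence of conjugate points.

For (ii) it suffices to show that $\p_s[q(t,(s,s))]$ is invertible at $s=z$. Otherwise there is a nonzero solution $(Y,P)$ of the linearization of \eqref{eq:ham} with $P(0)=0$ and $Y(t)=0$. Then $t<0$. The field that equals $Y$ on $[t,0]$ and vanishes on $[-1,t]$ has zero second variation, which is a contradiction.

For (iii), let $\ell(t,q,r)$ be the length of the ray that passes $q$ at time $t$ and ends at $r$, measured from time $t$ on. Then $Q=\ell_{rr}$ and $\p_t\ell=H(t,q,-\ell_q)$. Differentiating this equation twice in $r$ gives $\frac d{dt}\ell_{rr}=\ell_{rq}H_{pp}\ell_{qr}$ along the ray. The matrix $\ell_{qr}$ is invertible.
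\end{proof}

We next forget the geometry and record the bounds that the estimates will use.

\begin{definition}
Let $A\ge1$. An $A$-bounded system is a function $H(t,q,p)$ of $t\in[-1,1]$, $q\in\R^m$ and $p\in\C^m$, $|q|,|p|\le1/A$, that is smooth on the closed intervals of some finite partition of $[-1,1]$, holomorphic in $p$, real for real $p$, and satisfies the following.
\begin{enumerate}
\item[(a)] $\|H(t,\cdot)\|_{C^{n+3}}\le A$ for all $t$, $H_{pp}\ge A^{-1}$ for real $p$, and $(q,p)=(0,0)$ solves \eqref{eq:ham}.
\item[(b)] The solutions $(Y,P)$ of the linearization of \eqref{eq:ham} at $(0,0)$ satisfy, for all $t$ and $t'$,
\[
|Y(t)|+|Y(t')|\ge A^{-1}|t-t'|\,|(Y,P)(-1)|.
\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:center}
Let $w_0\in\W$. In the variables $q-q(t,w_0)$ and $p-p(t,w_0)$, the reflected rays near $w_0$ are the orbits of a system that is $A$-bounded for all large $A$. The action of this system has the same mixed Hessian $\p_s\p_r$ as $T(w_0+\cdot)$.
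\end{lemma}

\begin{proof}
The translation adds to $H$ a function that is affine in $(q,p)$, and it changes the action by boundary terms. So only (b) needs a proof. Suppose that there are normalized solutions and times with $|Y(t)|+|Y(t')|=o(|t-t'|)$, and pass to a convergent subsequence. If $t-t'$ does not tend to zero, the limit gives conjugate points. If it does, we average $\dot Y=H_{pq}Y+H_{pp}P$ between $t$ and $t'$. Since $H_{pp}$ is uniformly positive, $P(t)\to0$. Then the limit solution is zero, contrary to the normalization.
\end{proof}

By (a), (b) and the inverse function theorem, there is $\rho_A\in(0,1/A]$ such that the orbits of every $A$-bounded system are parametrized by $w=(q(-1),q(1))$, $|w|\le\rho_A$. The maps $w\mapsto(q,p)(t,w)$ and their inverses are bounded in $C^2$ in terms of $A$. We may therefore regard $\p_{p_1},\dots,\p_{p_m}$, at each time $t$, as vector fields in the variable $w$. For a covector $\xi$ at $w=0$ put
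\[
J(t,\xi)=\big(\xi(\p_{p_1}),\dots,\xi(\p_{p_m})\big).
\]
Then $J(t,\xi)=0$ if and only if $\xi\in\Lambda(t,0)$. The linearized flow is symplectic, so $J(\cdot,\xi)$ is the component $Y$ of the linearized solution that is symplectically dual to $\xi$. Hence
\begin{equation}\label{eq:J}
|J|+|\p_tJ|\le C|\xi|,\qquad |J(t,\xi)|+|J(t',\xi)|\ge C^{-1}|t-t'||\xi|,
\end{equation}
where $C$ depends only on $A$.

\subsection{Functions that are constant on the rays satisfy uniform estimates}
Fix an $A$-bounded system and a real function $h\in C_0^\infty(\{|w|<\rho\})$, where $\rho\le\rho_A$. As a function of $(t,q,p)$, it is supported in $|(q,p)|\le C\rho$ and satisfies
\begin{equation}\label{eq:transport}
\p_th+\X h=0,\qquad \X=H_p\cdot\p_q-H_q\cdot\p_p .
\end{equation}
Let
\[
U_k=\nabla_p^kh,\qquad Z_k=\nabla_wU_k .
\]
These tensors are continuous in $t$, and $|Z_k|$ is comparable to $|\nabla_qU_k|+|U_{k+1}|$. We denote by $|\cdot|_t$ the $L^2$ norm at time $t$. Up to a constant, it does not matter whether it is taken in $w$ or in $(q,p)$. We put
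\[
\|f\|^2=\int_{-1}^1|f|_t^2\,dt,\qquad L_k=\sum_{j<k}\|Z_j\| .
\]
In this subsection the constants depend only on $A$, $k$ and the parameters shown as subscripts. They do not depend on $\rho$.

\begin{lemma}\label{lem:energy}
Let $k\ge1$. If $\rho$ is small in terms of $A$ and $k$, then
\[
\|Z_k\|\le C\big(\|U_{k+1}\|+L_k+|Z_k|_{-1}+|Z_k|_1\big).
\]
\end{lemma}

\begin{proof}
We work in the real variables $(q,p)$, with dual variables $(\eta,\zeta)$ and the unitary Fourier transform. Multiply $H$ by a cutoff function that depends only on $A$ and equals one near the support of $h$. Then $\X$ is a divergence free vector field on $\R^{2m}$, bounded in $C^{n+2}$. Near the support of $h$, Cauchy's estimates bound the $p$-derivatives of all orders of its coefficients. Write
\[
U=U_k,\qquad G=H_{pp},\qquad G_0(t)=G(t,0,0).
\]

\emph{Step 1. The quadratic form.} Consider the symmetric bilinear form
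\[
B(f,g)=\sum_l\langle\p_{q_l}f,\p_{p_l}g\rangle_{L^2}=\int(\eta\cdot\zeta)\,\wh f\cdot\overline{\wh g}\;d\eta\,d\zeta .
\]
Let $\omega=\eta/(1+|\eta|^2)^{1/2}$ and $0<\delta<1$. Let $\sfM$ be the Fourier multiplier in $q$ that acts on $k$-tensors by the symmetric matrix
\[
\sfM(\eta)=\omega^{\otimes k}(\omega^{\otimes k})^T+\delta I .
\]
It satisfies $|\eta|\,|\sfM(\eta)-\sfM(\eta')|\le C|\eta-\eta'|$. Thus, by Young's inequality, $\p_q[\sfM,f]$ is bounded on $L^2$ by $C\sup_p\int|\eta||\wh f(\eta,p)|\,d\eta$. For the coefficients $f$ of $\X$ this quantity is bounded in terms of $A$. Therefore
\begin{equation}\label{eq:comm}
|\nabla_q[\sfM,\X]U|_t\le C|Z_k|_t .
\end{equation}
Set $E(t)=B(\sfM U,U)$. This function is continuous and piecewise smooth, and $|E(t)|\le C|Z_k|_t^2$.

\emph{Step 2. Its derivative.} We write $\approx$ for an equality up to an error bounded by
\[
C\rho|Z_k|_t^2+C|Z_k|_t\Big(|U_{k+1}|_t+\sum_{j<k}|Z_j|_t\Big).
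\]
Differentiating \eqref{eq:transport} $k$ times in $p$ gives
\[
-\p_tU=\X U+K_G+R,
\]
where
\[
(K_G)_{i_1\dots i_k}=\sum_{j=1}^k\sum_lG_{i_jl}\,\p_{q_l}\prod_{j'\ne j}\p_{p_{i_{j'}}}h .
\]
The remainder $R$ is a linear combination of $U_k$ and of $\nabla_{q,p}U_j$, $j\le k-2$. Its coefficients and their $p$-derivatives are bounded. Hence $|\nabla_pR|\le C(|U_{k+1}|+\sum_{j<k}|Z_j|)$, and $B(R,\sfM U)\approx0$. Since $|G-G_0|\le C\rho$ on the support of $h$, we also have
\[
|\nabla_p(K_G-K_{G_0})|\le C\rho|Z_k|+C|Z_{k-1}|.
\]
It follows that
\[
-E'\approx2B(\X U,\sfM U)+2B(K_{G_0},\sfM U).
\]

As $\X$ is skew-symmetric,
\[
B(\X f,g)+B(f,\X g)=\sum_l\langle[\p_{q_l},\X]f,\p_{p_l}g\rangle+\sum_l\langle\p_{q_l}f,[\p_{p_l},\X]g\rangle .
\]
Here $[\p_{p_l},\X]=(G\p_q)_l-H_{p_lq}\cdot\p_p$. We use this with $f=\sfM U$ and $g=U$. Together with \eqref{eq:comm}, it gives
\begin{align*}
2B(\X U,\sfM U)&=B([\sfM,\X]U,U)+B(\X\sfM U,U)+B(\sfM U,\X U)\\
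&\approx\langle\nabla_q\sfM U,G\nabla_qU\rangle\approx\int(G_0\eta\cdot\eta)\,\mu\,|\wh h|^2,
\end{align*}
where $\mu(\eta,\zeta)=(\omega\cdot\zeta)^{2k}+\delta|\zeta|^{2k}$.

The Fourier transforms of $U$ and $K_{G_0}$ are $i^k\zeta^{\otimes k}\wh h$ and $i^k\big((G_0\eta\cdot\p_\zeta)\zeta^{\otimes k}\big)\wh h$. Thus
\[
2B(K_{G_0},\sfM U)=\int(\eta\cdot\zeta)(G_0\eta\cdot\p_\zeta\mu)\,|\wh h|^2 .
\]
Adding these, and using that $\omega$ is parallel to $\eta$, we obtain $-E'\approx\int e\,|\wh h|^2$ with
\[
e=(G_0\eta\cdot\eta)\big((2k+1)(\omega\cdot\zeta)^{2k}+\delta|\zeta|^{2k}\big)+2k\delta|\zeta|^{2k-2}(G_0\eta\cdot\zeta)(\eta\cdot\zeta).
\]

\emph{Step 3. Positivity.} For $|\eta|\ge1$, the absolute value of the last term of $e$ is at most
\[
C\delta|\eta|^2|\zeta|^{2k-1}|\omega\cdot\zeta|\le|\eta|^2\Big(\frac{\delta}{2A}|\zeta|^{2k}+C'\delta(\omega\cdot\zeta)^{2k}\Big),
\]
with $C$ and $C'$ independent of $\delta$. Fix $\delta$ so that $C'\delta\le1/A$. Then, for all $\eta$,
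\[
e\ge\frac\delta{2A}|\eta|^2|\zeta|^{2k}-C|\zeta|^{2k}.
\]
Hence $\int e|\wh h|^2\ge\frac{\delta}{2A}|\nabla_qU|_t^2-C|Z_{k-1}|_t^2$. We integrate over $[-1,1]$. Since $E$ is continuous, only the boundary terms at $t=\pm1$ appear. For small $\rho$ the errors can be absorbed, and the claim follows.
\end{proof}

From now on the Fourier transform is taken in $w$, with dual variable $\xi$.

\begin{lemma}\label{lem:prop}
Let $k\ge1$. If $\rho$ is small in terms of $A$ and $k$, then
\begin{equation}\label{eq:apriori}
\|Z_k\|\le C\big(L_k+|Z_k|_{-1}+|Z_k|_1\big).
\end{equation}
Moreover, for $\kappa>0$ and $\mathcal C_\kappa=\{\xi;\ |J(t,\xi)|\ge\kappa|\xi|\text{ for all }t\}$,
\begin{equation}\label{eq:cone}
\|\wh U_{k+1}(1,\cdot)\|_{L^2(\mathcal C_\kappa)}\le C_\kappa\big(|Z_k|_{-1}+L_k+\rho\|Z_k\|\big).
\end{equation}
\end{lemma}

\begin{proof}
In the variables $(t,w)$ the operator $\p_t+\X$ becomes $\p_t$. Put $W=U_{k+1}$. By the definition of $W$, and by differentiating \eqref{eq:transport} $k+1$ times in $p$,
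\[
W=\mathsf A(t,w)Z_k,\qquad \p_tW=\mathsf B(t,w)Z_k+O\Big(\sum_{j<k}|Z_j|\Big).
\]
The matrices $\mathsf A$ and $\mathsf B$ are uniformly bounded and Lipschitz in $w$. Freezing them at $w=0$, we get
\[
\wh W=iJ(t,\xi)\otimes\wh U_k+e_1,\qquad |\p_t\wh W|\le C|\xi||\wh U_k|+|e_2|,
\]
where $\|e_1\|+\|e_2\|\le C(\rho\|Z_k\|+L_k)$.

Fix $\xi\ne0$, and let $I$ be an interval on which $|J(t,\xi)|\ge\kappa|\xi|$. There $|\xi||\wh U_k|\le\kappa^{-1}(|\wh W|+|e_1|)$. Gronwall's inequality gives, for $t,t'\in I$,
\begin{equation}\label{eq:gron}
|\wh W(t,\xi)|^2\le C_\kappa\Big(|\wh W(t',\xi)|^2+\int_{-1}^1(|e_1|^2+|e_2|^2)(\tau,\xi)\,d\tau\Big).
\end{equation}
Taking $t=1$ and $t'=-1$, and integrating over $\mathcal C_\kappa$, we obtain \eqref{eq:cone}.

To prove \eqref{eq:apriori}, let $\e>0$ and let $t_\xi$ minimize $|J(\cdot,\xi)|$. If the minimum is at least $\e|\xi|$, we use \eqref{eq:gron} on all of $[-1,1]$. Otherwise, \eqref{eq:J} gives $|J|\le C\e|\xi|$ for $|t-t_\xi|\le\e$, and so $|\wh W|\le C\e|\wh Z_k|+|e_1|$ for these $t$. The remaining times form at most two intervals, and each of them contains an endpoint of $[-1,1]$. On them $|J|\ge(2C)^{-1}\e|\xi|$ by \eqref{eq:J}, so we can use \eqref{eq:gron} with $t'=\pm1$. Integration in $t$ and $\xi$ yields
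\[
\|W\|\le C\e\|Z_k\|+C_\e\big(|Z_k|_{-1}+|Z_k|_1+\rho\|Z_k\|+L_k\big).
\]
We insert this in Lemma \ref{lem:energy}, and choose first $\e$ and then $\rho$ small.
\end{proof}

\subsection{Oscillations of the travel time are conormal to pencils}
Let $N\ge4$ and let $\xi_0\ne0$ be a covector at $0\in\R^{2m}$. Consider smooth functions $S_\nu$, $\nu=1,2,\dots$, on a fixed neighborhood of $0$. We say that they \emph{oscillate at order $N$ in the direction $\xi_0$} if they converge in $C^N$ to a smooth function $S$ and, uniformly,
\begin{equation}\label{eq:osc}
\nabla^{N+1}S_\nu=\nu^{1/2}\Big(\re(ge^{i\nu\psi})\,(d\psi)^{\otimes(N+1)}+o(1)\Big).
\end{equation}
Here $\psi$ is smooth and real, $g$ is smooth and complex, $d\psi(0)=\xi_0$ and $g(0)\ne0$.

\begin{proposition}\label{prop:range}
Let $S_\nu$ oscillate at order $N$ in the direction $\xi_0$. Suppose that there are $A$-bounded systems $H_\nu$, with $A$ independent of $\nu$, whose actions $T_\nu$ satisfy $\p_s\p_rT_\nu=\p_s\p_rS_\nu$ on a fixed neighborhood of $0$. Then
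\[
\min_{t\in[-1,1]}|J_\nu(t,\xi_0)|\to0\qquad\text{as }\nu\to\infty .
\]
\end{proposition}

No relation between $N$ and $A$ is assumed. In particular, the systems $H_\nu$ may be much rougher than the functions $S_\nu$.

\begin{proof}
Suppose that the minimum is at least $2\kappa|\xi_0|>0$ along a subsequence. Put $\sigma_\nu=-\p_sS_\nu$ and $\pi_\nu=\p_rS_\nu$, and define $\sigma$ and $\pi$ in the same way from $S$. The mixed Hessians of $T_\nu$ have uniformly bounded inverses. Hence $(s,\sigma)$ and $(r,\pi)$ are coordinates near $0$, and so are $(s,\sigma_\nu)$ and $(r,\pi_\nu)$, on a fixed ball.

By \eqref{eq:mom}, the initial momentum of $H_\nu$ differs from $\sigma_\nu$ by a function of $s$, and the final momentum differs from $\pi_\nu$ by a function of $r$. Thus at $t=-1$ the operator $\p_p$ is the derivative in $\sigma_\nu$ for fixed $s$. At $t=1$ it is the derivative in $\pi_\nu$ for fixed $r$, that is,
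\[
D_\nu=(\p_s\p_rS_\nu)^{-1}\p_s .
\]
Let $D$ be the limit of $D_\nu$. Our assumption at $t=-1$ and $t=1$ gives $\p_r\psi(0)\ne0$ and $D\psi(0)\ne0$.

\emph{Step 1. A function that is regular at the source.} Let $\rho>0$ be small and let
\[
h_\nu=\chi(s,\sigma_\nu),
\]
where $\chi$ is smooth, real, and supported so close to $(0,\sigma(0))$ that $h_\nu$ is supported in $|w|<\rho$ for large $\nu$. Define $\chi_1$ by $\chi_1(r,\pi)=\chi(s,\sigma)$. Consider the vector field
\[
Y=-\p_\sigma\chi\cdot\p_s-\p_\pi\chi_1\cdot\p_r ,
\]
where the coefficients are evaluated at $(s,\sigma)$ and $(r,\pi)$. We may require $\p_\sigma\chi=0$ at $w=0$ and still give $\p_\pi\chi_1$ any value there. Since $\p_r\psi(0)\ne0$, we can thus arrange that $Y\psi(0)\ne0$.

Let $U_k$ and $Z_k$ be defined by $h_\nu$ and $H_\nu$. At $t=-1$ we have $U_k=(\nabla_\sigma^k\chi)(s,\sigma_\nu)$. Hence, as $\nu\to\infty$,
\begin{equation}\label{eq:entry}
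|Z_k|_{-1}=O(1)\qquad\text{for all }k .
\end{equation}

\emph{Step 2. The function at the receiver.} Write $h_\nu=\chi_1(r,\pi_\nu)+f_\nu$. The first term contributes $O(1)$ to every $Z_k$ at $t=1$. The second is $f_\nu=\Theta(w,\nabla(S_\nu-S))$, where
\[
\Theta(w,\xi)=\chi(s,\sigma-\xi_s)-\chi_1(r,\pi+\xi_r).
\]
We have $\Theta(w,0)=0$ and $\p_\xi\Theta(w,0)=Y$. Therefore $f_\nu\to0$ in $C^{N-1}$, and
\[
\nabla^Nf_\nu=\nu^{1/2}\big(v_\nu(d\psi)^{\otimes N}+o(1)\big),\qquad v_\nu=\re(ge^{i\nu\psi})\,Y\psi .
\]
The coefficients of $D_\nu$ converge in $C^{N-2}$ and are $O(\nu^{1/2})$ in $C^{N-1}$. In $\nabla_wD_\nu^{N-1}f_\nu$, their derivatives of order $N-1$ are multiplied by $\nabla f_\nu=o(1)$. So at $t=1$ we have $Z_k=O(1)$ for $k\le N-2$, and
\begin{equation}\label{eq:exit}
\begin{aligned}
Z_{N-1}&=\nu^{1/2}\big(v_\nu\,d\psi\otimes(D\psi)^{\otimes(N-1)}+o(1)\big),\\
U_N&=\nu^{1/2}\big(v_\nu\,(D\psi)^{\otimes N}+o(1)\big).
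\end{aligned}
\end{equation}
The $L^2$ norm of $v_\nu$ tends to $\lambda=2^{-1/2}\|g\,Y\psi\|_{L^2}>0$.

\emph{Step 3. The contradiction.} The norm $\|Z_0\|$ is bounded. By \eqref{eq:apriori}, \eqref{eq:entry} and induction, so are the norms $\|Z_k\|$, $k\le N-2$. One more application of \eqref{eq:apriori} gives
\[
\|Z_{N-1}\|\le\nu^{1/2}(C\lambda+o(1)).
\]
If $\rho$ is small, a fixed conic neighborhood of $\{\pm d\psi(w);\ |w|\le\rho\}$ lies in the cone $\mathcal C_\kappa$ of every $H_\nu$ in our subsequence. By non-stationary phase, the Fourier transform of $v_\nu(D\psi)^{\otimes N}$ tends to zero in $L^2$ outside that neighborhood. Hence \eqref{eq:exit} and \eqref{eq:cone}, with $k=N-1$, give in the limit
\[
\lambda\min_{|w|\le\rho}|D\psi|^N\le C\rho\lambda .
\]
The constant $C$ is independent of $\rho$ and $\chi$. This is impossible for small $\rho$.
\end{proof}

\subsection{Generic data locate the conormals of the pencils}
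We first produce oscillations by small changes of the model.

\begin{lemma}\label{lem:signal}
Consider a model and a family of reflected rays as in Section \ref{sec:unfold}. Let $w_0\in\W$, $\eta\in\R^m\setminus\{0\}$ and $N\ge4$.
\begin{enumerate}
\item[(i)] Suppose that $t_0\in(-1,0)$ is not a jump time and that $q(t_0,w_0)\ne q(-t_0,w_0)$. There are $u_\nu\in C^\infty(M)$, supported in a fixed compact set and tending to zero in $C^{N-1}$, such that the travel times of $e^{u_\nu}F$, centered at $w_0$, oscillate at order $N$ in the direction $\eta\cdot d_wq(t_0,w_0)$.
\item[(ii)] The same holds for $t_0=0$ if, instead, the medium is kept fixed and $u_\nu$ is added to the function whose graph is $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\beta$ be a bump function that equals one near the point $(t_0,q(t_0,w_0))$. We take its support so small that it misses the interfaces and the returning parts of the rays near $w_0$. Put
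\[
u_\nu=\e\beta\cos(\nu k),\qquad k(t,q)=\eta\cdot(q-q(t,w_0))+(t-t_0)^2,\qquad \e=\nu^{-N}.
\]
The first variation of $T(w)$ is the integral $Iu_\nu(w)$ of $u_\nu$ over the ray $w$, with respect to its length. For $w$ near $w_0$, the function $t\mapsto k(t,q(t,w))$ has one critical point on the relevant interval, and it is non-degenerate. Let $\psi(w)$ be the critical value. Then $d\psi(w_0)=\eta\cdot d_wq(t_0,w_0)$. By stationary phase,
\[
Iu_\nu=\nu^{-N-1/2}\re\big(e^{i\nu\psi}(g_0+O(\nu^{-1}))\big),\qquad g_0(w_0)\ne0,
\]
where the term $O(\nu^{-1})$ is estimated with all its derivatives. It now suffices to show that the perturbed travel time $T_\nu$ satisfies
\begin{equation}\label{eq:rem}
\|T_\nu-T-Iu_\nu\|_{C^j}\le C_j\e^2\nu^{j+2}
\end{equation}
near $w_0$, since the right side tends to zero for $j\le N+1$.

Let $x_\tau(t,w)=(q,p)$ be the ray of $e^{\tau u_\nu}F$ with ends $w$, for $0\le\tau\le1$. The Hamilton vector field is perturbed by a term whose derivatives of order $j$ are $O(\e\nu^{j+1})$. Near any point $w_1$ write
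\[
w=w_1+\nu^{-1}w',\qquad x_\tau(t,w)=x_0(t,w)+\nu^{-1}x'(t,w').
\]
Then $x'$ solves the boundary value problem for the linearization of \eqref{eq:ham} at the ray $x_0$, with two additional terms. One is $O(\nu^{-1})$ and vanishes at $x'=0$, and the other is $O(\e\nu^2)$. Both bounds hold for all derivatives in $(x',w')$ on bounded sets. The linear problem is invertible, as there are no conjugate points. By the implicit function theorem, $x'=O(\e\nu^2)$ with all derivatives in $w'$.

The $\tau$-derivative of the travel time is the integral of $u_\nu$ over $x_\tau$, with respect to the length of $e^{\tau u_\nu}F$. By the above, it differs from $Iu_\nu$ by $O(\e^2\nu^2)$, with all derivatives in $w'$. Integration in $\tau$ gives \eqref{eq:rem}.

(ii) Use tubular coordinates $(q,l)$ in which $\Sigma=\{l=u(q)\}$. Let $f(w,q,l)$ be the sum of the distances from $s$ and $r$ to the point $(q,l)$. Then $T(w)$ is the non-degenerate minimum of $f(w,q,u(q))$ in $q$. Also $\p_lf\ne0$, because both momenta are close to the same conormal of $\Sigma$. Take
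\[
u_\nu=\e\beta(q)\cos(\nu\eta\cdot q),\qquad \e=\nu^{-N-1/2},
\]
with $\beta=1$ near $q(0,w_0)$. The first variation of $T$ is $(\p_lf)\,u_\nu(q(0,w))$, which has the required form with $\psi(w)=\eta\cdot q(0,w)$. The same rescaling, applied to the equation for the critical point, gives \eqref{eq:rem} for the remainder.
\end{proof}

When \eqref{eq:data} holds, we use $\phi$ to choose the coordinates on $\wt\Gamma$. Then the reflected rays of both models are parametrized by the same set $\W$, which we shrink when needed, and
\begin{equation}\label{eq:mixed}
\p_s\p_r\wt T=\p_s\p_rT\qquad\text{on }\W .
\end{equation}
The objects of the second model are marked by a tilde.

\begin{proposition}\label{prop:generic}
In the setting of Theorem \ref{thm:main} there is a dense $G_\delta$ set $\mathcal G\subset C^\infty(M)$ such that, for $c\in\mathcal G$, for every normal ray and for every second model, \eqref{eq:data} implies
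\begin{equation}\label{eq:incl}
\Lambda(t,w)\subset\bigcup_{\theta\in[-1,1]}\wt\Lambda(\theta,w)\qquad\text{for all $w$ near $(z,z)$}
\end{equation}
and all $t\in[-1,0]$. In the setting of Theorem \ref{thm:refl}, the same holds with $t=0$ for a dense $G_\delta$ set of reflectors.
\end{proposition}

\begin{proof}
Given a function $c_0$ and a normal ray of $e^{c_0}F_0$, fix coordinates as in Section \ref{sec:unfold}. There are open sets $\mathcal U\ni c_0$ and $\W$ such that the rays $q_c(t,w)$ and their lengths $T_c(w)$ are defined for $c\in\mathcal U$ and $w\in\W$. They have no conjugate points, and they depend continuously on $c$, with all derivatives in $w$. A normal ray is determined by its initial covector and its length. So the pairs $(c,\gamma)$ form a second countable space, and countably many such charts cover it. We fix one chart. The inclusion \eqref{eq:incl} does not depend on the choice of coordinates.

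Let $t_0\in(-1,0)$, $w_0\in\W$ and $\eta\ne0$ be rational, with $t_0$ not a jump time. Let $A$ be an integer such that the closed ball of radius $\rho_A$ about $w_0$ lies in $\W$. Put $\xi_c=\eta\cdot d_wq_c(t_0,w_0)$. Let $\mathcal E$ be the set of those $c\in\mathcal U$ for which $q_c(t_0,w_0)\ne q_c(-t_0,w_0)$ and there is an $A$-bounded system such that
\begin{itemize}
\item its action has the mixed Hessian of $T_c(w_0+\cdot)$ on $|w|\le\rho_A$;
\item $|J(t,\xi_c)|\ge1/A$ for all $t\in[-1,1]$.
\end{itemize}

We claim that $\mathcal E$ is nowhere dense. Suppose that it is dense in a nonempty open set $\mathcal O\subset\mathcal U$, and pick $c\in\mathcal E\cap\mathcal O$. There is $N\ge4$ such that $c+u\in\mathcal O$ whenever $u$ is small enough in $C^{N-1}$ on a suitable compact set. Take $u_\nu$ from Lemma \ref{lem:signal}(i). For large $\nu$ we have $c+u_\nu\in\mathcal O$. Choose $c_\nu\in\mathcal E$ so close to $c+u_\nu$ that their travel times differ by less than $1/\nu$ in $C^{N+1}$ near $w_0$, and that $\xi_{c_\nu}\to\xi_c$.

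The functions $T_{c_\nu}(w_0+\cdot)$ oscillate at order $N$ in the direction $\xi_c$. For large $\nu$, the systems attached to $c_\nu$ satisfy $|J_\nu(t,\xi_c)|\ge1/(2A)$ for all $t$. This contradicts Proposition \ref{prop:range} and proves the claim.

Let $\mathcal G$ be the complement of the union of the closures of the countably many sets $\mathcal E$. By Baire's theorem it is a dense $G_\delta$ set. Let $c\in\mathcal G$ and assume \eqref{eq:data}. Take rational $t_0,w_0,\eta$ as above, with $w_0$ near $(z,z)$ and $q_c(t_0,w_0)\ne q_c(-t_0,w_0)$. If $\xi_c$ belonged to no space $\wt\Lambda(\theta,w_0)$, then \eqref{eq:mixed} and Lemma \ref{lem:center}, applied to the second model, would give $c\in\mathcal E$ for large $A$. So $\xi_c$ belongs to one of these spaces.

By Lemma \ref{lem:basic}(i), the equality $q_c(t_0,w)=q_c(-t_0,w)$ cannot hold on an open set of $w$. The triples $(t_0,w_0,\eta)$ just considered are therefore dense. Since $\theta$ ranges over a compact interval, \eqref{eq:incl} follows by continuity.

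For reflectors the proof is the same, with $t_0=0$ and Lemma \ref{lem:signal}(ii), and without the condition $q(t_0,w_0)\ne q(-t_0,w_0)$. Here $q(0,w)$ denotes the reflection point in local coordinates of $\Sigma_0$.
\end{proof}

\subsection{The pencils of the two models coincide}
This is where we use $n\ge3$.

\begin{lemma}\label{lem:points}
Assume \eqref{eq:data}, and suppose that \eqref{eq:incl} holds on $\W$ for some $t\in[-1,0]$. Then for each $w\in\W$ there is a unique $\theta=\theta(t,w)$ with $V(t,w)=\wt V(\theta,w)$. The point
\[
\wt x(t,w)=\big(\theta(t,w),\,\wt q(\theta(t,w),w)\big)
\]
is constant on each connected component of each pencil at time $t$. If $t=0$, then $\theta=0$.
\end{lemma}

\begin{proof}
We have $\p_r\wt T=\p_rT+db(r)$. In the coordinates $(r,\pi)$ of the first model, $\wt V(\theta,w)$ is therefore the graph of a symmetric matrix for $\theta<1$. It differs from the matrix of Lemma \ref{lem:basic}(iii) by the Hessian of $b$. We denote it by $\wt Q(\theta,w)$, and we still have $\p_\theta\wt Q>0$.

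By counting dimensions, $\Lambda(t,w)\cap\wt\Lambda(\theta,w)\ne\{0\}$ if and only if $V(t,w)\cap\wt V(\theta,w)\ne\{0\}$. This does not happen for $\theta=1$, since $\wt V(1,w)=V(1,w)$. For $\theta<1$ it means that $\wt Q(\theta,w)-Q(t,w)$ is singular. The ordered eigenvalues of this matrix increase strictly in $\theta$, so there are at most $m$ such values of $\theta$.

By \eqref{eq:incl}, $\Lambda(t,w)$ is now covered by finitely many of the spaces $\wt\Lambda(\theta,w)$. Hence it equals one of them. The corresponding $\theta$ is determined by
\begin{equation}\label{eq:theta}
\tr\wt Q(\theta,w)=\tr Q(t,w).
\end{equation}
So $\theta$ is continuous in $w$, and it is smooth where its value is not a jump time of the second model.

Let $\mathcal P$ be a component of a pencil at time $t$. Its tangent space is $\wt V(\theta,w)=\ker d_w\wt q(\theta,w)$. Where $\theta$ is not a jump time, we thus have on $\mathcal P$
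\[
d\wt x=\big(1,\p_\theta\wt q(\theta,w)\big)\,d\theta .
\]
Suppose that $d\theta\ne0$ at such a point of $\mathcal P$. Nearby, $\wt x$ is then a function of $\theta$ alone, and its derivative is the velocity of the ray $w$ of the second model. All the rays in a level set of $\theta$ have the same position and the same velocity at time $\theta$, so they coincide. This is impossible, because the level set has dimension $m-1\ge1$.

Hence $\theta$ is locally constant on $\mathcal P$ wherever it is not a jump time. It takes only countably many values on $\mathcal P$ and is continuous, so it is constant. Then $\wt q(\theta,w)$ has zero differential on $\mathcal P$, and it is constant too.

Finally, let $t=0$. By our choice of $\W$, each pencil is connected and contains a normal ray $w=\iota w$. For this ray, \eqref{eq:sym} in the two models gives
\[
\wt V(-\theta,w)=\iota\wt V(\theta,w)=\iota V(0,w)=V(0,w)=\wt V(\theta,w).
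\]
By Lemma \ref{lem:basic}(i), $\theta=0$.
\end{proof}

\subsection{The metrics $F$ and $\Psi^*\wt F$ coincide}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal G$ be as in Proposition \ref{prop:generic}. Then Lemma \ref{lem:points} applies for all $t\in[-1,0]$. We have $\theta(-1,w)=-1$ and $\theta(0,w)=0$. By \eqref{eq:theta} and Lemma \ref{lem:basic}(iii), after $\W$ is shrunk, the map $(t,w)\mapsto(\theta(t,w),w)$ is a bi-Lipschitz homeomorphism of $[-1,0]\times\W$. It is a local diffeomorphism, also at the two ends, wherever neither $t$ nor $\theta$ is the level of an interface.

Using Lemma \ref{lem:basic}(ii) in both models, we define $\Psi$ on a tube around $\gamma$ by
\begin{equation}\label{eq:Psi}
\Psi\big(t,q(t,w)\big)=\wt x(t,w),
\end{equation}
where $w$ runs over the normal rays. This map is bi-Lipschitz, it satisfies (i), and it is smooth at the points described in (ii).

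For each $t$, the functions $(q,p)(t,\cdot)$ are coordinates on $\W$, with bounds uniform in $t$. So every $w$ close enough to $(z,z)$ can be joined, within its pencil at time $t$, to a normal ray. By Lemma \ref{lem:points}, \eqref{eq:Psi} holds for all these $w$. Thus $\Psi$ maps the outgoing part of each ray $w$ onto the outgoing part of the ray $w$ of the second model.

Let $x_0$ be an interior point of the tube such that neither $x_0$ nor $\Psi(x_0)$ lies on an interface. Let $s_0\in\Gamma$ be the initial point of the normal ray through $x_0$. For $(s,x)$ near $(s_0,x_0)$, let $w$ be the reflected ray that starts at $s$ and passes through $x$ on its outgoing part. By \eqref{eq:mom} and \eqref{eq:data},
\begin{equation}\label{eq:ds}
\p_s\wt d(s,\Psi(x))=\p_s\wt T(w)=\p_sT(w)+da(s)=\p_sd(s,x)+da(s).
\end{equation}
Hence $\wt d(s,\Psi(x))=d(s,x)+a(s)+f(x)$ for some smooth function $f$.

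Let $\mathcal S$ and $\wt{\mathcal S}$ be the unit cospheres of $F$ and $\Psi^*\wt F$ in $T^*_{x_0}M$, and let $\xi_1=df(x_0)$. As there are no conjugate points, the covectors $\p_xd(s,x_0)$ fill an open subset of $\mathcal S$ when $s$ varies. On this subset,
\[
(\Psi^*\wt F)^*(x_0,\xi+\xi_1)=1 .
\]
The hypersurface $\mathcal S$ is connected and analytic, and the left side is analytic near every point where it equals one. So the identity holds on all of $\mathcal S$. Then $\mathcal S+\xi_1$ is open and closed in $\wt{\mathcal S}$, and hence $\mathcal S+\xi_1=\wt{\mathcal S}$. Both $\mathcal S$ and $\wt{\mathcal S}$ are compact and symmetric about the origin. It follows that $\xi_1=0$ and $\Psi^*\wt F=F$ at $x_0$. By continuity the equality extends to $\Gamma$ and $\Sigma$. This proves (ii).

On the outgoing part of a ray, (ii) applies at all but finitely many points. So $\Psi$ preserves the length of this part. The returning part of $w$ is the reversed outgoing part of $\iota w$. Hence $\wt T=T$, that is, $a(s)+b(r)=0$.
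\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:refl}]
Let $\Psi$ map the end point of each normal ray near $\gamma$ to the end point of the normal ray of the second model with the same initial point. By Lemma \ref{lem:basic}(ii), this is a germ of a diffeomorphism. By Proposition \ref{prop:generic} and Lemma \ref{lem:points} with $t=0$, it maps the reflection point of every ray $w$ to the reflection point of the ray $w$ of the second model. Thus \eqref{eq:ds} holds for $x\in\Sigma$.

As $T$ and $\wt T$ are symmetric, $a-b$ is constant. Therefore
\[
\wt d(s,\Psi(x))-d(s,x)-\tfrac12\big(a(s)+b(s)\big)
\]
does not depend on $s$. It vanishes when $s$ is the initial point of the normal ray that ends at $x$, by \eqref{eq:data} with $r=s$.
\end{proof}

\section{Application for acoustic and elastic waves}\label{sec:appl}
In geometric optics, $T(s,r)$ is the arrival time at $r$ of the primary reflection of a pulse sent from $s$. We take these arrival times as the data.

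\subsection{Isotropic wave speeds}
A piecewise smooth wave speed $v>0$ in $\R^n$ defines the medium $F=|dx|/v$. In this case no ambiguity in the coordinates remains.

\begin{corollary}
Let $n\ge3$ and let $(\R^n,|dx|/v_0,\Gamma,\Sigma)$ be a model. For $c$ in a dense $G_\delta$ subset of $C^\infty(\R^n)$, the speed $v=e^{-c}v_0$ has the following property.

Let $(\R^n,|dx|/\wt v,\Gamma,\wt\Sigma)$ be any model. Suppose that normal rays $\gamma$ and $\wt\gamma$ of the two models leave a point $z\in\Gamma$ to the same side of $\Gamma$, and that
\[
\wt T(s,r)=T(s,r)+a(s)+b(r)\qquad\text{near }(z,z).
\]
Then $\wt\gamma=\gamma$, $\wt v=v$ almost everywhere in a tube around $\gamma$, and $\wt\Sigma=\Sigma$ near the end of $\gamma$.
\end{corollary}

\begin{proof}
The map $\Psi$ of Theorem \ref{thm:main} is bi-Lipschitz, and its differential is conformal almost everywhere. By Liouville's theorem in the form proved by Reshetnyak \cite{Re}, such a map of a domain in $\R^n$, $n\ge3$, is a M\"obius transformation. It fixes an open piece of $\Gamma$ pointwise. So it is either the identity, or the reflection in a sphere or a hyperplane that contains this piece. A reflection would exchange the two sides of $\Gamma$.
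\end{proof}

\subsection{Anisotropic elastic media}
Let $c_{ijkl}(x)$ be a strongly elliptic stiffness tensor and $\varrho(x)>0$ a density in $\R^3$, both smooth up to the interfaces. Assume, as in \cite{dHILS}, that the largest eigenvalue $\lambda(x,\xi)$ of the matrix $\varrho^{-1}c_{ijkl}\xi_j\xi_k$ is simple for $\xi\ne0$, also in the limit at the interfaces. The rays of the quasi-pressure waves are the geodesics of the metric with dual norm $F^*=\lambda^{1/2}$.

\begin{corollary}
Fix such a stiffness tensor, a density $\varrho_0$, and disjoint surfaces $\Gamma$ and $\Sigma$ that do not meet the interfaces. For $c$ in a dense $G_\delta$ subset of $C^\infty(\R^3)$, the conclusions of Theorem \ref{thm:main} hold for the quasi-pressure waves of the medium with density $e^{2c}\varrho_0$. The second medium may be any elastic medium of the above kind.
\end{corollary}

\begin{proof}
A simple eigenvalue is smooth in $x$ and extends holomorphically in $\xi$. The function $\lambda(x,\cdot)$ is even. It is the maximum, over unit vectors $u$, of the uniformly positive definite quadratic forms $\xi\mapsto\varrho^{-1}c_{ijkl}u_i\xi_j\xi_ku_l$. So it is strongly convex, and $F$ is admissible. Multiplying the density by $e^{2c}$ multiplies $F$ by $e^c$.
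\end{proof}

For anisotropic media the metric is recovered up to a change of coordinates that fixes $\Gamma$. Travel times cannot detect such a change.

\section*{Appendix A: The assumptions cannot be omitted}

\noindent{\bf Example A1.}
This is a simple case of the classical rearrangement of layers \cite{GM}. Let $\beta\in C_0^\infty((-\frac18,\frac18))$ be small and not identically zero. For $\tau\in[\frac14,\frac12]$ consider the metrics
\[
g_\tau=dt^2+G_\tau(t)^{-1}|dq|^2,\qquad G_\tau(t)=1+\beta(t-\tau),
\]
on $\R\times\R^{n-1}$. Let $\Gamma=\{t=0\}$, and let $\Sigma$ be any hypersurface that is $C^2$-close to $\{t=2\}$.

The momentum $p$ is constant along the geodesics. A nearly vertical geodesic crosses the slab $0\le t\le1$ with the horizontal displacement and the length
\[
\int_0^1\frac{G_\tau(t)\,p}{\sqrt{1-G_\tau(t)|p|^2}}\,dt\qquad\text{and}\qquad\int_0^1\frac{dt}{\sqrt{1-G_\tau(t)|p|^2}} .
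\]
Neither depends on $\tau$. So all these models have the same function $T$ near the diagonal. No two of them are related by an isometry that fixes $\Gamma$, because the distance from $\Gamma$ to the support of the curvature depends on $\tau$.

Thus the exceptional set in Theorem \ref{thm:main} can be nonempty, even arbitrarily close to the Euclidean metric. Since $\Sigma$ is arbitrary, the example also shows that the conclusion of Theorem \ref{thm:refl} cannot be strengthened to a determination of the medium.

\medskip

\noindent{\bf Example A2.}
Any smooth reversible Finsler metric can be perturbed, within that class, in a set of directions that no ray near $\gamma$ takes. This does not change $T$. Some rigidity in the fibers, such as the analyticity that we assume, is therefore needed for conclusion (ii) of Theorem \ref{thm:main}.

\end{document}
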